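# The speed exponent of a group depends on the generating set

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β ∈ (3/4, 4/5) we construct a finitely generated group with two finite symmetric generating sets. For the first, simple random walk has expected displacement of order n^{3/4}. For the second, it has expected displacement n^{β+o(1)}. Thus the speed exponent is not an invariant of the group.

## 1. Introduction

Let S be a finite symmetric generating set of a group Γ, and let Xₙ be simple random walk on the Cayley graph. The *speed* is L_S(n) = 𝔼|Xₙ|_S. The *speed exponent* is lim log L_S(n)/log n, when this limit exists.

It has been an open problem whether the order of growth of L_S, or even its exponent, depends only on Γ. See Thompson [T] and the introduction of Amir [A]. Naor and Peres [NP] define their invariant β\*(Γ) as a supremum over generating sets.

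**Previous results.** The order of the speed is known to be independent of S for:

- nonamenable groups, where it is n;
- virtually nilpotent groups [HS];
- certain polycyclic and metabelian groups [T];
- groups with controlled Følner pairs (see [EZ, §2.2]).

The bound L_S(n) ≥ c√n holds on every infinite group [LP], and the decay of return probabilities is always independent of S [PS]. Erschler [E], Amir and Virág [AV], and Brieussel and Zheng [BZ] realised successively larger families of speed functions.

In the other direction, the Liouville property is unstable for non-transitive graphs [L], mixing times of finite Cayley graphs are unstable [HK], and linear speed need not be monotone in the rates of the generators [LW]. To my knowledge, no group was known to have two generating sets whose speeds have unbounded ratio.

**Theorem.** For every β ∈ (3/4, 4/5) there are a group Γ, finite symmetric generating sets S and S′, and constants c, C > 0 such that, for all n ≥ 2,

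$$c\,n^{3/4}\le L_S(n)\le C\,n^{3/4},\qquad c\,n^{\beta}\le L_{S'}(n)\le C\,n^{\beta}\log^9 n .$$

So both speed exponents exist, and they differ. In particular, the speed exponent is not a quasi-isometry invariant of Cayley graphs. Both walks have sublinear speed, so the theorem does not decide whether the Liouville property is stable. It makes no claim about entropy.

**Method.** Section 4 uses an excursion decomposition like the one that Benjamini, Duminil-Copin, Kozma and Yadin [BDKY] use to study harmonic functions on iterated wreath products. Over a recurrent base, they follow one lamp and cut time into excursions. The lamp then performs its own random walk, one step per excursion, and an excursion reaches distance r with probability inversely proportional to the resistance.

We let a lamp collect different generators at different distances along two lines. Changing the weight of one line by a constant factor changes the law of the lamp's walk at every scale. The lamp groups are iterated wreath products, and the word metric sees a norm on them that alternates maxima and sums. For one walk, the branching of excursions falls on the maxima. For the other, it falls on the sums. The constant gain at each scale compounds to a power of n.

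Several ingredients come from elsewhere. Permutational wreath products are used to control speed in [AV]. Diagonal products with generators at distant sites come from [BZ]. Isolating one site by a commutator goes back to [NN]. Iterated mixed norms are used to compound constants in [Q].

## 2. Construction

Choose ε ∈ (0, 1/4) so that

$$\beta=\frac12+\frac{3}{10+8\varepsilon}.$$

Let q be a power of 2, sufficiently large in terms of ε. Let A be the elementary abelian group of order q. For k ≥ 1 set

$$\lambda=q^{1+\varepsilon},\qquad m_k=q^{2k}+1,\qquad \ell_k=q^{(4+3\varepsilon)k}.$$

Constants c, C may depend on ε and q. Constants written C₀ are absolute.

Permutations act on the right. In a wreath product, g_v denotes the value of g at the point v, so that (gh)_v = g_v h_{vg}.

### 2.1 The lamp groups

Fix an odd m. Let Λ₀ = M₀ ⋊ H₀ be the dihedral group with M₀ = ℤ/m and H₀ = {±1}, and let a be the standard generator of M₀. For i ≥ 1 put

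$$\Lambda_i=\Lambda_{i-1}\wr A,\qquad M_i=M_{i-1}^A,\qquad H_i=H_{i-1}\wr A .$$

Then Λᵢ = Mᵢ ⋊ Hᵢ. The group Mᵢ consists of the ℤ/m-valued functions on the leaves of the q-ary tree of height i. The group Hᵢ acts on it by tree automorphisms and sign changes.

Embed Λᵢ₋₁ in Λᵢ as the coordinate 0 ∈ A. For i ≥ 1, let Aᵢ be the top copy of A in Λᵢ. Put A₀ = H₀, and fix a surjective homomorphism A → A₀.

Define N and K on Mᵢ recursively. On M₀, let N(c) = |c| be the distance from c to 0 in ℤ/m, and let K(c) = 1_{c≠0}. For i ≥ 1 and F ∈ {N, K}, put

$$F\big((c_b)_{b\in A}\big)=\begin{cases}\max_b F(c_b),& i\text{ odd},\\ \sum_b F(c_b),& i\text{ even}.\end{cases}$$

Both functions are Hᵢ-invariant. Extend them to Λᵢ by F(ch) = F(c). The extensions are symmetric and subadditive, vanish on Hᵢ, satisfy the same recursion, and are compatible with the embeddings. On Λ₂ⱼ we have K ≤ qʲ.

Put t₀ = a. For odd i, let tᵢ have all q coordinates equal to tᵢ₋₁. For even i, let tᵢ = tᵢ₋₁. Thus tᵢ is the indicator of a set Tᵢ of leaves. Its w-th power has N = |w mod m| and K ≤ 1.

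**Lemma 1.**

(a) If c ∈ Mᵢ and K(c) ≤ κ, with κ an integer, then c is a sum of κ elements, each Hᵢ-conjugate to an element supported in Tᵢ.

(b) As a product of sets, H₂ₖ = A_{i₁}A_{i₂}⋯A_{i_r}, where each index i occurs at most q^{2k−i+1} times.

(c) For 0 ≤ i ≤ 2k there is a homomorphism φᵢ: Λ₂ₖ → Aᵢ that is the identity on Aᵢ and is trivial on M₂ₖ and on every other A_{i′}.

*Proof.* (a) Use induction on i; the case i = 0 is clear. For even i, split each coordinate c_b into K(c_b) terms. Conjugation by Aᵢ moves any such term to coordinate 0. For odd i, split every coordinate into κ terms. Group together the l-th terms of all coordinates, and conjugate by an element of (Hᵢ₋₁)^A.

(b) Setting the q coordinates one after another gives Hᵢ = (Hᵢ₋₁Aᵢ)^q. Iterate this identity.

(c) Start with the projection Λᵢ → Aᵢ, and extend it to each successive wreath product by summing over coordinates. ∎

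From now on, Λ⁽ᵏ⁾ denotes Λ₂ₖ with m = mₖ.

### 2.2 Sites

Let Ω = ℤ × {1,2}, viewed as two *tapes*, and let o = (0,1). Write W_Q = {(x,e) ∈ Ω : |x| ≤ Q}.

For k ≥ 1 and 0 ≤ i ≤ 2k+1, put D_{k,i} = ℓₖλ^{⌈i/2⌉}. Let γ(D) = D/(log₂D)³. Choose integers d_{k,i} ∈ [D_{k,i}, 2D_{k,i}] such that

$$|d_{k,i}-d_{k',i'}|\ge\gamma(D_{k,i})\quad\text{whenever }(k,i)\ne(k',i').\tag{1}$$

This can be done greedily, in increasing order of D = D_{k,i}. There are at most (log₂D)² earlier choices, and each excludes at most 3γ(D) integers. Since q is large, an admissible integer remains, and γ is increasing on the relevant range.

The *sites of factor k* are

$$z_{k,i}=\begin{cases}(d_{k,i},1),& i\text{ odd},\ i<2k,\\ (d_{k,i},2),& i\text{ even},\\ (-d_{k,i},1),& i=2k+1.\end{cases}$$

### 2.3 The group and the two walks

We work in (∏ₖΛ⁽ᵏ⁾)^Ω ⋊ Sym(Ω), and write g_{k,v} for the value of g at v in factor k. Let G be generated by the following elements.

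- The permutations τ₁ and τ₂, where τₑ shifts tape e by +1.
- The transposition σ of (0,1) and (0,2).
- The element α, with value a at o in every factor.
- The element θ, with value t₂ₖ at z_{k,2k+1} in factor k, for every k.
- For b ∈ A, the element ξ_b, with value b ∈ Aᵢ at z_{k,i} in factor k, for all k and all odd i < 2k.
- For b ∈ A, the element η_b, defined in the same way using the even i ≤ 2k.

The last four types have trivial permutation part, and all unspecified values are trivial. The elements ξ_bη_{b′} form a finite subgroup U.

Let |g| denote word length in these generators. For each k, the function Σ_v N(g_{k,v}) is subadditive and is at most 1 on generators. Hence

$$|g|\ge\sum_{v\in\Omega}N(g_{k,v})\qquad\text{for every }k.\tag{2}$$

Let ν give mass ω₁ to each of α^{±1}, θ^{±1}, τ₁^{±1}, and mass ω₂ to each of τ₂^{±1}, σ, where 6ω₁ + 3ω₂ = 1. Our step distribution is

$$\mu=\mathrm{unif}_U*\nu*\mathrm{unif}_U .$$

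The **fast walk** has ω₂ = ω₁. The **slow walk** has ω₂ = ω₁/⌈λ⌉. Both measures are symmetric and rational, and they have the same finite generating support.

**Proposition 2.** For the slow walk, 𝔼|Xₙ| is of order n^{3/4}. For the fast walk, cn^β ≤ 𝔼|Xₙ| ≤ Cn^β log⁹n.

*The theorem follows from Proposition 2.* For each of the two measures, choose positive integers n_g proportional to μ(g) on its support. Take r so large that (r+1)n_g ≤ 2ʳ in both cases. Put F = (ℤ/2)ʳ and Γ = G × F.

Choose subsets F_g = F_{g⁻¹} of F, of size (r+1)n_g, each containing 0 and a basis. Then {(g,f) : g ∈ supp μ, f ∈ F_g} is a symmetric generating set of Γ. Its simple random walk projects to the μ-walk on G. Its word length agrees with |g| up to multiplicative and additive constants. ∎

## 3. An upper bound on word length

We repeatedly use *sweeps*. A product ∏ₓ τₑˣ gₓ τₑ⁻ˣ, taken in order over |x| ≤ Q, telescopes to a word of length O(Q) + Σ|gₓ|.

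**Lemma 3.** For Q ≥ 2, every permutation supported in W_Q belongs to G and has length at most CQ log Q.

*Proof.* The transposition of (x,1) and (y,2) is τ₁⁻ˣτ₂⁻ʸστ₁ˣτ₂ʸ. So a product of such transpositions with a common value of y−x, and with x, y = O(Q), has length O(Q) by a sweep.

A product of disjoint transpositions ((x,1),(x+h,1)) with a common h takes three such sweeps. To see this, use (u v) = (u u′)(v u′)(u u′), with u′ the point opposite u on the other tape. The same holds on tape 2.

By Beneš's theorem [B], every permutation of {0,1}^D is a product of 2D−1 permutations, each of which changes only one coordinate. Enlarge W_Q to a box whose size is a power of 2. Identify this box with a cube, using the binary digits of the position and the tape index. Each of the O(log Q) factors then has length O(Q). ∎

**Lemma 4.** Let 0 ≤ i ≤ 2k, b ∈ Aᵢ and d = d_{k,i}. Let E ⊂ W_Q have even size. Let b[E] have value b on E in factor k, and be trivial in all other respects. Then b[E] ∈ G and

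$$|b[E]|\le C(Q+d)\log^4(Q+d).$$

*Proof.* Write z_{k,i} = (d,e), and let ζ be a generator with value b there. Put δ = ⌊γ(D_{k,i})/3⌋ and

$$\Xi=\prod_{x=0}^{\delta-1}\tau_e^x\zeta\tau_e^{-x}.$$

Consider tape e. By (1), on (d−δ, d] the element Ξ has value b in factor k and is trivial in all other factors. On (d, d+δ] it is trivial.

Let π be an involution exchanging s ≤ δ points of the first interval with s points of the second. Then ΞπΞ⁻¹π = b[supp π]. Conjugating by a permutation and using Lemma 3, we obtain b[E] at cost Cd log d for every even set E ⊂ W_{2d} of size at most 2δ. Any even subset of W_{2d} splits into O(log³d) such sets, so it costs Cd log⁴d.

For general E, conjugate by a permutation taking E to [1,|E|] × {1}. This costs CQ log Q. Cut this interval into blocks of length 2d, with a possibly shorter last block of even length, and sweep through the blocks. ∎

Call a finitely supported function f: Ω → Λ⁽ᵏ⁾ *balanced* if Σ_v φᵢ(f(v)) = 0 for every i, where each Aᵢ is written additively. We regard f as an element with trivial permutation part and trivial values in the other factors.

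**Lemma 5.** Let Q ≥ ℓₖ and κ ≥ 1 be integers. Suppose f is balanced, is supported in W_Q, and satisfies K(f(v)) ≤ κ for all v. Then f ∈ G and

$$|f|\le C\kappa\,q^{2k}Q\log^6Q.$$

*Proof.* **Step 1: f takes values in H₂ₖ.** Write every f(v) according to the fixed pattern in Lemma 1(b). Choose distinct spare points v₀, …, v₂ₖ in W_{2Q} ∖ W_Q.

Go through the pattern in order. At a position of type Aᵢ, and for each b ∈ Aᵢ, let E be the set of points that require b there. Add vᵢ to E if |E| is odd, and apply b[E].

The final value at vᵢ is Σ_v φᵢ(f(v)) = 0, so the result is f. Since λ ≤ q², we have d_{k,i} ≤ 2Qq^{i+1}. Also q^{2k} ≤ Q and k ≤ log Q. The total cost is therefore at most

$$C\sum_{i=0}^{2k}q^{2k-i}(Q+d_{k,i})\log^4Q\le Cq^{2k}Q\log^5Q.\tag{3}$$

Any function W_Q → H₂ₖ can be made balanced by giving it a suitable value at one point of W_{Q+1} ∖ W_Q. This *balanced extension* also satisfies (3).

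**Step 2: every f(v) lies in M₂ₖ and is supported in T₂ₖ.** Since mₖ is odd, we can expand f(v)/2 in binary:

$$f(v)=\sum_{0\le l\le\log_2m_k}2^{l+1}\mathbf 1_{T(v,l)},\qquad T(v,l)\subset T_{2k}.$$

There is an element Θₗ ∈ G with trivial permutation part whose factor k equals 2ˡt₂ₖ on W_Q and is trivial elsewhere. Its other factors will not matter. To construct it, treat tape 1 by a translated sweep of θ^{2^l}. Then multiply by the conjugate of this element under the permutation exchanging the two tapes within W_Q. The length of Θₗ is at most

$$C(d_{k,2k+1}+2^lQ+Q\log Q)\le Cq^{2k}Q\log Q.$$

Let sₗ be a balanced extension of the function that, at v, changes the signs of the leaves in T(v,l). The commutator ΘₗsₗΘₗ⁻¹sₗ⁻¹ is trivial outside factor k and outside W_Q. At v ∈ W_Q it equals 2^{l+1}𝟏_{T(v,l)}. Multiplying over l produces f at cost Cq^{2k}Q log⁶Q.

**Step 3: the general case.** Write f = ch pointwise, with c(v) ∈ M₂ₖ and h(v) ∈ H₂ₖ. Step 1 applies to h. By Lemma 1(a), c is a product of κ conjugates of functions covered by Step 2. The conjugating functions take values in H₂ₖ, and replacing them by balanced extensions does not change the conjugates. ∎

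Now consider a word in the generators, with value g. The *particle v* is the point that starts at v and is moved by the successive letters. It collects the value of each letter at its current position. In factor k, the ordered product of these values is g_{k,v}.

Let xₑ be the running exponent sum of τₑ. Define:

- u(v), the exponent sum of the letters α^{±1} read while particle v is at o;
- w(x), the exponent sum of the letters θ^{±1} read while x₁ = x.

Suppose |x₁|, |x₂| ≤ P throughout the word, where P ≥ 2 is an integer. Particles outside W_P never reach either origin, so they just translate with their tape. Consequently, the permutation part of every prefix is a permutation of W_P followed by τ₁^{x₁}τ₂^{x₂}. In particular, particles starting in W_Q, with Q ≥ P, stay in W_{Q+P}.

For ℓₖ ≤ 6P put

$$\kappa_k=\max_{v\in W_{6P}}K(g_{k,v}),\qquad j_k=\max\{j\le k:\ell_k\lambda^j\le7P\}.$$

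If jₖ < k, no particle from W_{6P} reaches a site z_{k,i} with i > 2jₖ. In all cases its value lies in Λ_{2jₖ}, so

$$\kappa_k\le q^{j_k}.\tag{4}$$

**Proposition 6.** Under these assumptions,

$$|g|\le\sum_v|u(v)|+\sum_x|w(x)|+CP\log^6P\,\Big(1+\sum_{k:\ \ell_k\le6P}q^{2k}(1+\kappa_k)\Big).$$

*Proof.* Let b(x) be the sum of the subscripts of the ξ-letters read while x₁ = x. Define b′(x) in the same way for η and x₂. Let g_α have value a^{u(v)} at v in every factor, and let π be the permutation part of g. Put

$$g'=g_\alpha\cdot\prod_x\tau_1^x\theta^{w(x)}\tau_1^{-x}\cdot\prod_x\tau_1^x\xi_{b(x)}\tau_1^{-x}\cdot\prod_x\tau_2^x\eta_{b'(x)}\tau_2^{-x}\cdot\pi .$$

The element g_α takes two sweeps, using σα^{u(v)}σ on tape 2. With Lemma 3, this gives

$$|g'|\le\sum_v|u(v)|+\sum_x|w(x)|+CP\log P.$$

The element f = gg′⁻¹ has trivial permutation part, and f_{k,v} = g_{k,v}(g′_{k,v})⁻¹. This value is trivial in two cases.

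- Suppose v ∉ W_{5P}. The particle translates within distance P of v. That interval contains at most one site of factor k, because successive sites of one factor on a half-tape have distances in ratio at least λ/2. So g_{k,v} and g′_{k,v} are products of the same commuting elements.
- Suppose v ∈ W_{5P} and ℓₖ > 6P. Then both values equal a^{u(v)}.

Thus f is the product of its components in the factors with ℓₖ ≤ 6P, and each component is supported in W_{6P}. Each component is balanced, because the homomorphism h ↦ Σ_v φᵢ(h_{k,v}) takes the same value on g and g′. Finally, K(g′_{k,v}) ≤ 2. Apply Lemma 5 with Q = 6P and κ = κₖ + 2. ∎

## 4. Excursions of one lamp

Under either random walk, a particle performs a recurrent Markov chain on Ω. It crosses each adjacent edge of tape 1 with probability ω₁. It crosses each adjacent edge of tape 2, and the edge joining the origins, with probability ω₂. Otherwise it stays put.

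Fix k and a particle. Cut the sequence of steps at the particle's visits to o. The resulting *excursions* are independent and identically distributed. A step spent at o counts as an excursion.

The *level* of an excursion is the largest i for which it visits z_{k,i}, or 0 if it visits no such site. The value it collects in factor k has the following form.

- At level 0, it lies in Λ₀.
- At level i, with 1 ≤ i ≤ 2k, it lies in Hᵢ. Its projection to Aᵢ is uniform, because a uniform element of U is applied on arrival at z_{k,i}.
- At level 2k+1, it is a power of t₂ₖ.

By gambler's ruin, an excursion visits z_{k,i} with probability rᵢ = ω₁/d_{k,i} for odd i, and rᵢ = ω₂/(d_{k,i}+1) for even i. Let ρᵢ be the probability that the level is at least i. For 1 ≤ i ≤ 2k+1 we have rᵢ ≤ ρᵢ ≤ rᵢ + rᵢ₊₁ + r₂ₖ₊₁, with r₂ₖ₊₂ = 0. Since ω₁ ∈ [1/9, 1/6], this gives, **with absolute implied constants**,

$$\rho_i\asymp\ell_k^{-1}\lambda^{-\lceil i/2\rceil}\ \ \text{(fast)},\qquad \rho_i\asymp\ell_k^{-1}\lambda^{-\lceil (i+1)/2\rceil}\ \ \text{(slow)}.\tag{5}$$

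The ratio ρᵢ/ρᵢ₊₁ therefore has the following order.

| | i odd (maximum) | i even (sum) |
|---|---|---|
| slow walk | λ | 1 |
| fast walk | 1 | λ |

For 0 ≤ i ≤ 2k, an *i-epoch* is the sequence of excursions preceding the first excursion of level greater than i. All its partial products lie in Λᵢ.

For i ≥ 1, the excursions of level exactly i cut an i-epoch into (i−1)-epochs ℰ₀, …, ℰ_J. Here J is geometric:

$$\mathbb P(J\ge l)=(1-\rho_{i+1}/\rho_i)^l.$$

Given J and the separating excursions, the ℰₗ are independent copies of an (i−1)-epoch.

The *address* bₗ ∈ A of ℰₗ is the projection to Aᵢ of the product preceding it. The sub-epoch ℰₗ changes only coordinate bₗ of Λᵢ = Λᵢ₋₁ ≀ A. We have b₀ = 0. Given J, the addresses b₁, …, b_J are independent, uniform, and independent of the sub-epochs.

### 4.1 Epochs of the slow walk

Put p = 16/ε. Let Yᵢ be the maximum of K over the partial products of an i-epoch.

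**Lemma 7.** For the slow walk and 0 ≤ j ≤ k, we have ‖Y₂ⱼ‖ₚ ≤ q^{(ε+2/p)j}.

*Proof.* Clearly Y₀ ≤ 1. For i ≥ 1, let S_b be the sum of the variables Yᵢ₋₁ of the sub-epochs with address b. The separating excursions have values in Hᵢ. Hence Yᵢ ≤ Σ_b S_b for even i, and Yᵢ ≤ max_b S_b for odd i.

Write Cₚ for constants depending only on p. A geometric variable J satisfies ‖J+1‖ₚ ≤ Cₚ(1+𝔼J).

For even i we have 𝔼J ≤ C₀. Conditioning on J and applying Minkowski's inequality gives ‖Yᵢ‖ₚ ≤ Cₚ‖Yᵢ₋₁‖ₚ.

For odd i, the number of l ≥ 1 with bₗ = b is geometric, with mean 𝔼J/q ≤ C₀q^ε. Therefore

$$\|Y_i\|_p\le q^{1/p}\max_b\|S_b\|_p\le C_p\,q^{\varepsilon+1/p}\|Y_{i-1}\|_p .$$

Take q so large that Cₚ² ≤ q^{1/p}, and iterate. ∎

### 4.2 Epochs of the fast walk

Define *transversals*, which are sets of leaves, recursively.

- At height 0, the single leaf is a transversal.
- At odd height, choose one child and a transversal of its subtree.
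- At even height, choose a transversal in the subtree of every child and take their union.

Tree automorphisms preserve this family. A transversal V of height 2k has qᵏ leaves, and

$$N(c)\ge\sum_{y\in V}|c(y)|.\tag{6}$$

A collected letter a^{±1} contributes ha^{±1}h⁻¹ to the M-component of the product, where h is the H-component of the preceding product. This contribution is ±1 at a single leaf, and we say the letter is *deposited* there. The leaf does not depend on the exponents of the α-letters.

Call an epoch *full* if some transversal receives at least mₖ² deposits at each of its leaves.

**Lemma 8.** For the fast walk and 0 ≤ i ≤ 2k, an i-epoch is full with probability at least 1/2.

*Proof.* Use induction on i. An excursion collects a letter a^{±1} with probability 2ω₁. So a 0-epoch fails to be full with probability at most

$$m_k^2\rho_1/(2\omega_1)\le C_0/\lambda\le 1/2.$$

For odd i, the epoch is full whenever ℰ₀ is full.

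For even i ≥ 2, the epoch is full if every b ∈ A is the address of a full sub-epoch. Indeed, the preceding product carries a transversal of that sub-epoch to a transversal of the subtree at b. Put J₀ = ⌈2q log(4q)⌉. By (5) and the induction hypothesis, the failure probability is at most

$$\mathbb P(J<J_0)+q\Big(1-\frac1{2q}\Big)^{J_0}\le\frac{C_0J_0}{\lambda}+\frac14 .$$

This is at most 1/2 for large q, because λ = q^{1+ε}. ∎

## 5. Proof of Proposition 2

It suffices to consider large n. We use the notation of Section 3 for the word given by the first n steps.

### 5.1 The terms of order n^{3/4}

Let Pₙ be the maximum of |x₁| and |x₂| up to time n, so that 𝔼Pₙ ≤ C√n. Condition on everything except the exponents of the letters α^{±1} and θ^{±1}.

Then u(v) is a sum of n_v independent signs, where Σn_v ≤ n and at most 4Pₙ+2 of the n_v are nonzero. Likewise w(x) is a sum of n′ₓ independent signs, with the same bounds. Cauchy–Schwarz gives, for both walks,

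$$\mathbb E\sum_v|u(v)|+\mathbb E\sum_x|w(x)|\le Cn^{3/4}.\tag{7}$$

For a matching lower bound, take k so large that mₖ, ℓₖ > 2n. For |x| ≤ n, the particle (−d_{k,2k+1}−x, 1) collects the w(x)-th power of t₂ₖ. By (2),

$$\mathbb E|X_n|\ge\mathbb E\sum_x|w(x)|\ge c\,\mathbb E\sum_x\sqrt{n'_x}.$$

We have 𝔼Σn′ₓ = 2ω₁n. The return probability bound for the lazy walk x₁ gives 𝔼Σ(n′ₓ)² ≤ Cn^{3/2}. By Hölder's inequality,

$$\mathbb E\sum_x n'_x\le\Big(\mathbb E\sum_x\sqrt{n'_x}\Big)^{2/3}\Big(\mathbb E\sum_x(n'_x)^2\Big)^{1/3}.$$

Hence 𝔼|Xₙ| ≥ cn^{3/4}. This is the lower bound for the slow walk.

For the two upper bounds, put P = ⌈√n log n⌉. Call an event *negligible* if its probability decays faster than every power of n. Since |Xₙ| ≤ Cn, negligible events may be discarded. By the maximal form of Azuma's inequality, {Pₙ > P} is negligible. So Proposition 6 applies, and its sum has O(log n) terms.

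### 5.2 Upper bound for the slow walk

Fix k with ℓₖ ≤ 6P. Put j = jₖ and R = 7P/ℓₖ, so that R ≥ λʲ. Fix a particle v ∈ W_{6P}.

When Pₙ ≤ P, this particle stays in W_{7P} up to time n. Each of its excursions reaches (7P+1, 1) with probability ω₁/(7P+1). So, outside a negligible event, it completes at most B = ⌈P log²n⌉ excursions by time n.

Among its first B excursions, the number with level greater than 2j is binomial. By (5), its mean is at most CRλ⁻ʲ log²n. By Chernoff's bound, outside a negligible event this number is at most

$$I=\lceil C'R\lambda^{-j}\log^2n\rceil,$$

for a suitable constant C′.

These estimates are uniform in k and v. Let 𝒢 be the event that Pₙ ≤ P and that they hold for all such k and v. The complement of 𝒢 is negligible.

The segment before the first visit to o stays in one component of Ω ∖ {o}. It therefore collects either an element of H₂ₖ or a power of t₂ₖ, and so has K ≤ 1. The same bound holds for the final incomplete excursion and for any single excursion. Thus, on 𝒢,

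$$K\big((X_n)_{k,v}\big)\le2+I+\sum_{l=0}^{I}Y^{(l)},$$

where the Y⁽ˡ⁾ are the variables Y₂ⱼ of the particle's successive 2j-epochs. By Lemma 7, the right side has Lᵖ norm at most CIq^{(ε+2/p)j}.

Taking the maximum over the O(P) particles costs a factor CP^{1/p}. Since λ⁻ʲq^{εj} = q⁻ʲ and q^{2j} ≤ 6P, we obtain

$$\mathbb E[(1+\kappa_k)\mathbf 1_{\mathcal G}]\le CP^{2/p}(\log^2n)\,Rq^{-j}.$$

By (4), the same expectation is at most 2qʲ. The geometric mean of these two bounds is CP^{1/p}(log n)√R. The expectation is also at most 2qᵏ. Consequently

$$q^{2k}\,\mathbb E[(1+\kappa_k)\mathbf 1_{\mathcal G}]\le CP^{1/p}(\log n)\min\big\{q^{3k},\ \sqrt P\,q^{-3\varepsilon k/2}\big\}.$$

The minimum is at most P^{1/2−3ε/16}: use the first entry if qᵏ ≤ P^{1/8}, and the second otherwise. Recall that 1/p = ε/16. Proposition 6 and (7) now give

$$\mathbb E|X_n|\le Cn^{3/4}+CP^{3/2-\varepsilon/8}\log^8n\le Cn^{3/4}.$$

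### 5.3 Upper bound for the fast walk

For j = jₖ we have j ≤ k and q^{(4+3ε)k+(1+ε)j} ≤ 7P. The ratio

$$\frac{2k+j}{(4+3\varepsilon)k+(1+\varepsilon)j}$$

increases with j/k, so it is at most 3/(5+4ε) = 2β−1. By (4), q^{2k}(1+κₖ) ≤ CP^{2β−1}. Proposition 6 and (7) give

$$\mathbb E|X_n|\le Cn^{3/4}+CP^{2\beta}\log^7n\le Cn^\beta\log^9n.$$

### 5.4 Lower bound for the fast walk

The graph Ω consists of four rays attached to the two origins. The return time to the pair of origins has tail O(s^{−1/2}), and an excursion contains a bounded expected number of such returns. So the duration Δ of an excursion satisfies 𝔼 min(Δ,n) ≤ C√n.

It follows that there is c₁ > 0 such that, for every particle v = (x,1) with |x| ≤ c₁√n, each of the following has probability at least 0.9.

1. The particle reaches o by time n/2.
2. Its first ⌈c₁√n⌉ excursions take at most n/2 steps in total.

The first is the standard hitting estimate on ℤ. The second is Markov's inequality for the truncated durations.

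Let k be the largest integer with C₁ℓₖλ^{k+1} ≤ √n, where C₁ is a large constant. By (5), we can choose C₁ so that c₁√n ρ₂ₖ₊₁ ≥ 10. Then the following also has probability at least 0.9.

3. The particle's first 2k-epoch ends within those ⌈c₁√n⌉ excursions.

By Lemma 8, with probability at least 0.2 the particle completes a full 2k-epoch by time n. On this event, some transversal V has received at least mₖ² deposits at each leaf.

Condition on everything except the exponents of the α-letters. This determines the event and a choice of V. At each leaf y ∈ V, the M-component c of (Xₙ)_{k,v} is a constant plus a sum of at least mₖ² independent signs. Hence

$$\mathbb E\cos\big(2\pi c(y)/m_k\big)\le\cos(2\pi/m_k)^{m_k^2}\le\tfrac12 .$$

Since 1 − cos s ≤ |s|, the conditional expectation of |c(y)| is at least mₖ/(4π). By (6),

$$\mathbb E\,N\big((X_n)_{k,v}\big)\ge \frac{m_kq^k}{20\pi}\ge \frac{q^{3k}}{20\pi}.$$

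Sum over these particles and apply (2). The maximality of k gives q^{(5+4ε)k} ≥ c√n, so

$$\mathbb E|X_n|\ge c\sqrt n\,q^{3k}\ge c\,n^{\frac12+\frac3{10+8\varepsilon}}=c\,n^\beta .$$

This proves Proposition 2 and the theorem. ∎

## 6. Arbitrarily small changes of weights

**Corollary.** For every δ > 0, the group G carries two symmetric probability measures with the same finite generating support, whose ratio lies in [1−δ, 1+δ], and whose lower speed exponents liminf log 𝔼|Xₙ|/log n differ. The same holds for upper speed exponents.

*Proof.* Divide the line segment between the slow and fast measures so finely that consecutive measures have ratio in [1−δ, 1+δ]. The exponents at the endpoints differ, so they differ for some consecutive pair. ∎
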